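\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\ko}{{\mathcal O}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\trianglelefteq}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Proof}{\noindent{\bf Proof:} }

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{{\Large\bf The modality of parabolic subgroups of general linear groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

If an algebraic group acts with infinitely many orbits, one would like to know
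at least on how many parameters they depend. This number is the ``modality''
of the action. A much studied case is the action of a parabolic subgroup $P$
on the Lie algebra $\fn$ of its unipotent radical. The problem of finding its
modality, $\md P$, goes back to Popov and R\"ohrle \cite{PR}. Let
$P\subset GL_n$ have $t$ diagonal blocks. Hille and R\"ohrle \cite{HR} proved
that $\md P=0$ exactly when $t\le5$. By the work of Dlab and Ringel \cite{DR}
and of Br\"ustle and Hille \cite{BH}, the classification of the orbits is tame
for $t=6$ and wild for $t\ge7$, the growth of the modality being linear in the
first case and quadratic in the second. Explicit lower bounds were given by
R\"ohrle \cite{Ro}. In the wild range, however, exact values seem to have been
found only in small rank, mostly by computer (cf.\ \cite{JR}, \cite{GMR} and
the tables in \cite{GG}).

The difficulty lies in the upper bound. Since $P$ has a dense orbit in $\fn$,
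all parameters are carried by degenerate strata, and in the wild case these
cannot be listed. In this paper we determine $\md P$ for every parabolic
subgroup of $GL_n$ over an algebraically closed field of any characteristic.
Arrange the block sizes so that $d_1\ge\dots\ge d_t$, and let $j\ge0$ be the
least integer with $(6-j)d_{j+1}\le d_{j+1}+\dots+d_t$. Then for $t\ge7$
\[
\md P=1+\left\lfloor\frac{(d_{j+1}+\dots+d_t)^2}{2(6-j)}
-\frac{d_{j+1}^2+\dots+d_t^2}{2}\right\rfloor ,
\]
while $\md P=d_6$ for $t=6$ (cf.\ Theorem \ref{main}).

For the proof we replace elements of $\fn$ by chains of lattices over
$k[[x]]$. Such chains are Cohen--Macaulay modules over an order, and we
parametrize them by projective varieties of ``sandwiched'' lattices, as
Kn\"orrer \cite{Kn} and Drozd and Greuel \cite{DG} do. As in Kac's theory of
quiver representations \cite{Kac}, we count chains together with a nilpotent
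endomorphism. Once the endomorphism is fixed, a chain can be cut in two and
each half can be reflected. This gives an inequality of Cauchy--Schwarz type
between the numbers of parameters for different parabolic subgroups (cf.\
Theorem \ref{double}), which is our main tool. Together with a comparison of
neighbouring block sizes, it reduces the upper bound for all the wild cases to
the tame case of six blocks (cf.\ Theorem \ref{reduce}). The tameness of that
case is the only deep result we quote. The matching lower bound is a dimension
count of the kind used in \cite{Ro}.

Our arguments are specific to the general linear group. For the other
classical groups we leave the problem open.

\section{Invariant subspaces}

Throughout, $k$ is an algebraically closed field and $\dim\emptyset=-\infty$.
If $Z$ is a constructible set and $Z\to S$ is a morphism, then the set $S_i$
of points whose fibre has dimension $i$ is constructible, and
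$\dim Z=\max_i(\dim S_i+i)$. Hence two sets over the same base can be compared
fibre by fibre. We use this without further mention.

\begin{lemma}\label{grass}
Let $y$ be a nilpotent operator on a space $W$ of dimension $w$, and let
$\gamma(j)$ be the dimension of the variety of $y$--invariant subspaces of
dimension $j$.
\begin{itemize}
\item[(a)] $\gamma(j)=\gamma(w-j)$ for all integers $j$.
\item[(b)] If $1\le j\le w/2$, then $\gamma(j)\le\gamma(j-1)+w-2j+1$.
\item[(c)] If $y^h=0$, $j\ge0$ and $w-2j>h$, then $\gamma(j+1)>\gamma(j)$.
\end{itemize}
\end{lemma}

\Proof Put $w_l=\dim(\ker y^l/\ker y^{l-1})$. A nilpotent $k[y]$--module $U$
with the analogous invariants $j_1\ge j_2\ge\dots$ embeds into $W$ if and only
if $j_l\le w_l$ for all $l$. In this case the submodules isomorphic to $U$
form a set of dimension
$\dim\operatorname{Hom}(U,W)-\dim\operatorname{Aut}U=\sum j_lw_l-\sum j_l^2$.
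Therefore
\[
\gamma(j)=\max\Bigl\{\sum_l j_l(w_l-j_l)\Bigm|
j_l\in{\mathbb Z},\ 0\le j_l\le w_l,\ \sum_l j_l=j\Bigr\}.
\]
We need not require the $j_l$ to decrease here, since sorting them preserves
the constraints and does not diminish the sum. The substitution
$j_l\mapsto w_l-j_l$ proves (a).

Take a sequence at which the maximum is attained. The numbers $w_l-2j_l$ have
sum $w-2j$ and are non--negative when $j_l=0$. So in case (b) there is an $l$
with $j_l\ge1$ and $w_l-2j_l\le w-2j$. Lowering this $j_l$ by one lowers the
sum by $w_l-2j_l+1$. In case (c) only the indices $l\le h$ contribute, so
$w_l-2j_l\ge2$ for some $l$. Raising this $j_l$ by one raises the sum by
$w_l-2j_l-1>0$, q.e.d.

\section{Flagged modules}

\begin{definition}
Let an algebraic group $G$ act on a variety, and let $Y$ be a $G$--stable
constructible subset. Denote by $Y_i$ the union of its orbits of dimension
$i$. The {\bf number of parameters} of $Y$ is $\pa Y=\max_i(\dim Y_i-i)$.
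\end{definition}

This number is additive on products. For a finite union it is the maximum of
the numbers of parameters of the pieces.

\begin{lemma}\label{corr}
Let $Y,Y'$ be such sets for groups $G,G'$, and let $\Gamma\subset Y\times Y'$
be constructible and $G\times G'$--stable. Suppose that $\Gamma$ projects onto
$Y$ and that its fibre over each point of $Y'$ consists of finitely many
$G$--orbits. Then $\pa Y\le\pa Y'$.
\end{lemma}

\Proof Let $Y_{ij}$ be the image in $Y$ of
$\Gamma_{ij}=\Gamma\cap(Y_i\times Y'_j)$. Then
\[
\dim Y_{ij}+j\le\dim\Gamma_{ij}\le\dim Y'_j+i,
\]
and $Y_i=\bigcup_jY_{ij}$, q.e.d.

\medskip
A {\bf type} is a sequence $d=(d_1,\dots,d_t)$ of non--negative integers. Put
$|d|=\sum d_i$ and $\|d\|^2=\sum d_i^2$, and let $\ell(d)$ be the number of
non--zero terms. Sums and inequalities of types are taken termwise, and
$\eps_i$ is the $i$--th unit vector. We write $(d',d'')$ for the concatenation
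of two types. Inside a type, $a^r$ means $r$ terms equal to $a$.

\begin{definition}
A {\bf flagged module} of type $d$ is a flag of vector spaces
$V=V_0\supset V_1\supset\dots\supset V_t=0$ with $\dim V_{i-1}/V_i=d_i$,
together with an operator $\xi$ on $V$ such that $\xi V_{i-1}\subset V_i$ for
all $i$.
\end{definition}

For a fixed flag these operators form the nilradical $\fn(d)$ of the Lie
algebra of its stabilizer $P(d)$, and the $P(d)$--orbits are the isomorphism
classes. Our aim is to calculate
\[
\md(d)=\md P(d)=\pa\fn(d).
\]
Zero terms may be inserted into $d$ or deleted from it at will.

We regard $V$ as a module over $\ko=k[[x]]$, with $x$ acting as $\xi$. By
passing to $V_0\oplus\dots\oplus V_{t-1}$, one identifies flagged modules with
the $\Delta$--filtered modules over the Auslander algebra of $k[x]/(x^t)$
(cf.\ \cite{HR}). In particular, the Krull--Schmidt theorem holds for them.
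Denote by $\fn(d)^{c,\mu}$ the constructible set of those which have exactly
$c$ indecomposable summands and for which $\dim V/\xi V=\mu$. Let $p(d)$ be
the number of parameters of the set of indecomposables in $\fn(d)$.

\begin{proposition}\label{KS}
Let $d=e^1+\dots+e^c$. The set of direct sums of indecomposables of types
$e^1,\dots,e^c$ has $\sum_\nu p(e^\nu)$ parameters. Hence
\[
\md(d)=\max\Bigl\{\sum_\nu p(e^\nu)\Bigm|\sum_\nu e^\nu=d\Bigr\}.
\]
In particular, $\md(d+d')\ge\md(d)+\md(d')\ge\md(d)$.
\end{proposition}

\Proof Consider the relation ``$M\simeq M_1\oplus\dots\oplus M_c$'' between
the given set and the product of the sets of indecomposables. By the
Krull--Schmidt theorem, Lemma \ref{corr} applies to it in both directions,
q.e.d.

\medskip
We shall need the following known result (\cite{DR}, \S7, and \cite{BH}).

\begin{theorem}\label{tame}
The category of flagged modules with $t=6$ is tame: up to isomorphism, all but
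finitely many indecomposables of a given type lie in finitely many
one--parameter families. Thus $p(d)\le1$ whenever $\ell(d)\le6$.
\end{theorem}

\section{Chains of lattices}

Fix an integer $m\ge1$ and put $E=\ko^m$.

\begin{definition}
A {\bf chain} of rank $m$ and type $d$ is a sequence
$L=(L_0\supset L_1\supset\dots\supset L_t)$ of $\ko$--lattices of full rank in
$k((x))^m$ such that $xL_{i-1}\subset L_i$ and $\dim L_{i-1}/L_i=d_i$.
Morphisms of chains are the $k((x))$--linear maps which respect all the
lattices.
\end{definition}

A chain $L$ defines the flagged module $M(L)=L_0/L_t$ with the flag $L_i/L_t$.
Two surjections of $E$ onto an $\ko$--module differ by an automorphism of $E$.
So we obtain a bijection between the isomorphism classes of chains of rank $m$
and those of flagged modules with at most $m$ generators over $\ko$.

Suppose that $M(L)\in\fn(d)^{c,\mu}$. The projective cover of each
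indecomposable summand of $M(L)$ gives a chain. This chain is indecomposable,
because its last lattice lies in the radical of the first, so that no non--zero
summand of it yields the zero module. The chain $L$ is the sum of these $c$
chains and $m-\mu$ constant chains of rank one. Thus it has $c+m-\mu$
indecomposable summands.

For $0\le s\le t$ let $X_s(d)$ be the set of chains with $L_s=E$. All their
members are sandwiched between $x^{-s}E$ and $x^{t-s}E$, so $X_s(d)$ is a
closed subvariety of a product of Grassmannians (cf.\ \cite{DG}, \S3). Choose
$N>t$. The finite--dimensional algebra $A=M_m(\ko/x^N\ko)$ acts on
$x^{-s}E/x^{t-s}E$, and the orbits of $G=A^\times$ in $X_s(d)$ are the
isomorphism classes of chains. Put
\[
\Sigma_s(d)=\{(y,L)\in A\times X_s(d)\mid
y\mbox{ is nilpotent and }yL_i\subset L_i\mbox{ for all }i\}.
\]

\begin{proposition}\label{count}
Let $\mu\le m$ and let $Y\subset\fn(d)^{c,\mu}$ be constructible and
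$P(d)$--stable. The pairs $(y,L)\in\Sigma_s(d)$ with $M(L)\in Y$ form a set of
dimension
\[
\dim A+\pa Y-c-(m-\mu).
\]
\end{proposition}

\Proof The quotients $L_i/L_t$ are vector bundles on $X_s(d)$, so the relation
$M(L)\simeq M$ is constructible. Let $Y'$ be the set of chains with
$M(L)\in Y$. Lemma \ref{corr}, applied in both directions, gives
$\pa Y'=\pa Y$.

For $L\in Y'$, the elements of $A$ preserving $L$ form the algebra
$A_L=\End L/x^NM_m(\ko)$. Its unit group is the stabilizer of $L$, so
$\dim A_L=\dim A-\dim(G\cdot L)$. The ideal $x^NM_m(\ko)$ lies in the radical
of $\End L$. Hence $A_L/\rad A_L\simeq\prod M_{n_i}(k)$, where
$\sum n_i=c+m-\mu$. The nilpotent elements of $A_L$ have codimension
$\sum n_i$. Thus the fibre of $\Sigma_s(d)$ over $L$ has dimension
$\dim A-\dim(G\cdot L)-(c+m-\mu)$, q.e.d.

\medskip
Consequently the numbers
\[
v(d)=v_m(d)=\dim\Sigma_s(d)-\dim A,\qquad g(d)=v(d)+\tfrac12\|d\|^2
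\]
depend neither on $s$ nor on $N$. They equal $-\infty$ if some $d_i$ exceeds
$m$. Propositions \ref{KS} and \ref{count} and Theorem \ref{tame} give at
once:

\begin{corollary}\label{first}
\begin{itemize}
\item[(a)] $p(d)\le1+\max_mv_m(d)$.
\item[(b)] If $\ell(d)\le6$, then $v_m(d)\le0$ for every $m$. Equality is
possible only if $d$ is a sum of types $e$ with $p(e)=1$.
\end{itemize}
\end{corollary}

Let us describe how one lattice of a chain can be varied. Take $1\le i<t$ and
put $a=d_i$, $b=d_{i+1}$. Forgetting $L_i$ maps $\Sigma_0(d)$ to the variety
$S$ of collections $(y,(L_l)_{l\ne i})$ which satisfy all the conditions not
involving $L_i$, together with
\[
L_{i-1}\supset L_{i+1}\supset x^2L_{i-1},\qquad \dim L_{i-1}/L_{i+1}=a+b.
\]
Note that $S$ depends on $a$ and $b$ only through $a+b$. At a point of $S$ let
$\rho$ be the rank of $x$ on $L_{i-1}/L_{i+1}$, and put
\[
W=(L_{i-1}\cap x^{-1}L_{i+1})/(xL_{i-1}+L_{i+1}).
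\]
This space is annihilated by $x$ and has dimension $w=a+b-2\rho$. The possible
lattices $L_i$ correspond to the $y$--invariant subspaces of $W$ of dimension
$b-\rho$. So, in the notation of Lemma \ref{grass}, the fibre of
$\Sigma_0(d)\to S$ has dimension
\begin{equation}\label{fibre}
\gamma(j),\qquad\mbox{where } j=b-\rho \mbox{ and } w-2j=a-b.
\end{equation}

\begin{proposition}\label{symm}
The number $v(d)$ does not change if the terms of $d$ are permuted, or if a
term $d_i\le m$ is replaced by $m-d_i$.
\end{proposition}

\Proof Interchanging $a$ and $b$ replaces $j$ by $w-j$ in (\ref{fibre}), so
the first claim follows from Lemma \ref{grass}(a). For the second we may now
suppose that $i=t$. When $y,L_0,\dots,L_{t-1}$ are given, the choice of $L_t$
is that of an invariant subspace of codimension $d_t$ in the $m$--dimensional
space $L_{t-1}/xL_{t-1}$. Apply Lemma \ref{grass}(a) again, q.e.d.

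\begin{theorem}\label{double}
For any two types $d'$ and $d''$,
\[
2v(d',d'')\le v(d',d')+v(d'',d'').
\]
The same inequality holds for $g$.
\end{theorem}

\Proof We may suppose that no term exceeds $m$. For $e=(e_1,\dots,e_s)$ put
$e^*=(m-e_s,\dots,m-e_1)$. The rule
\[
(L_0\supset\dots\supset L_s=E)\ \longmapsto\
(E\supset xL_{s-1}\supset x^2L_{s-2}\supset\dots\supset x^sL_0)
\]
is an isomorphism between the variety of chains of type $e$ ending at $E$ and
the variety of chains of type $e^*$ starting at $E$. It preserves invariance
under $y$.

Consider the varieties $\Sigma$ for the three types $(d',d'')$,
$(d',(d')^*)$ and $((d'')^*,d'')$. In each of them place $E$ at the junction
of the two halves, and use the same large $N$. For a nilpotent $y\in A$ let
$\alpha(y)$ be the dimension of the variety of $y$--invariant chains of type
$d'$ ending at $E$. Let $\beta(y)$ be the same for chains of type $d''$
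starting at $E$. The fibres of our three varieties over $y$ have dimensions
$\alpha(y)+\beta(y)$, $2\alpha(y)$ and $2\beta(y)$.

There is a constructible set $Z$ of nilpotent elements on which $\alpha$ and
$\beta$ are constant and for which $v(d',d'')=\dim Z+\alpha+\beta-\dim A$.
Then
\[
v(d',(d')^*)\ge\dim Z+2\alpha-\dim A,\qquad
v((d'')^*,d'')\ge\dim Z+2\beta-\dim A.
\]
By Proposition \ref{symm} the left--hand sides are $v(d',d')$ and
$v(d'',d'')$, and it remains to add the inequalities. Passing from $v$ to $g$
adds $\|d'\|^2+\|d''\|^2$ to both sides, q.e.d.

\medskip
Call a chain {\bf tight at} $i$ if $L_i=xL_{i-1}+L_{i+1}$, that is, if $j=0$
in (\ref{fibre}).

\begin{lemma}\label{tight}
Let $t\ge4$. The chains of rank $m$ which are tight at all $i=2,\dots,t-2$
form finitely many isomorphism classes.
\end{lemma}

\Proof Descending induction on $i$ gives $L_i=xL_{i-1}+L_{t-1}$ for
$2\le i\le t-2$. So these lattices are determined by $L_1$ and $L_{t-1}$.
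Choose a basis $u_1,\dots,u_m$ of $L_1$ such that the vectors
$u'_p=x^{\lambda_p}u_p$ form a basis of $L_{t-1}$. Here $0\le\lambda_p\le t-2$.
The chain is determined by the $\lambda_p$ and the two subspaces
\[
U=xL_0/xL_1\subset L_1/xL_1,\qquad
U'=L_t/xL_{t-1}\subset L_{t-1}/xL_{t-1}.
\]
Our bases identify both ambient spaces with $k^m$, graded by the $\lambda_p$.

Let $\lambda_p<\lambda_q$ and $z\in k$. The substitution
$u_q\mapsto u_q+zu_p$ preserves $L_1$ and $L_{t-1}$ and acts trivially on
$L_{t-1}/xL_{t-1}$. By Gaussian elimination, such substitutions transform $U$
into a graded subspace. Likewise, the substitutions $u'_p\mapsto u'_p+zu'_q$
preserve both lattices, act trivially on $L_1/xL_1$, and can be used to make
$U'$ graded. Finally, the graded automorphisms of $k^m$ act on both spaces at
once. In each homogeneous component we are left with a pair of subspaces up to
a linear automorphism, and there are only finitely many of these, q.e.d.

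\begin{proposition}\label{raise}
Let $d_1\ge\dots\ge d_t\ge1$, $t\ge4$ and $v(d)\ge0$. Then
$g(d)\le g(d+\eps_i-\eps_{i+1})$ for some $i$ with $3\le i<t$.
\end{proposition}

\Proof Calculate $v(d)$ using the order $e=(d_1,d_3,d_4,\dots,d_t,d_2)$. By
Lemma \ref{tight} and Proposition \ref{count}, the pairs whose chain is tight
at all of $2,\dots,t-2$ form a set of dimension less than $\dim A$. Hence, for
some $l$ in this range, the pairs whose chain is not tight at $l$ form a set
of dimension $\dim\Sigma_0(e)$.

Put $i=l+1$, so that $a=e_l=d_i$ and $b=e_{l+1}=d_{i+1}$. On this set we have
$1\le j\le w/2$ in (\ref{fibre}). Replacing $(a,b)$ by $(a+1,b-1)$ keeps the
base $S$ and replaces $j$ by $j-1$. Lemma \ref{grass}(b) gives
\[
v(d)\le v(d+\eps_i-\eps_{i+1})+a-b+1 .
\]
But $a-b+1$ is exactly the increase of $\frac12\|d\|^2$, q.e.d.

\medskip
The same fibres allow us to sharpen Corollary \ref{first}(b) without using the
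list of indecomposables for $t=6$.

\begin{proposition}\label{six}
Let $e=(e_1,\dots,e_6)$ be a type whose terms are not all equal. Then
$p(e)\le0$, and $v_m(e)\le-1$ for every $m$.
\end{proposition}

\Proof The second claim follows from the first and Corollary \ref{first}(b).
Suppose that $p(e)=1$ and $e_i\ne e_{i+1}$. Put $h=2^{6|e|}$, choose $c>h$ and
let $d=ce$. The direct sums of $c$ indecomposables of type $e$ have $c$
parameters. Those with two isomorphic summands have at most $c-1$, by Lemma
\ref{corr}. So, for some $m$, the set $Y\subset\fn(d)^{c,m}$ of sums of
pairwise non--isomorphic indecomposables of type $e$ has $c$ parameters. Use
this $m$ as the rank. By Proposition \ref{count}, the part $\Sigma'$ of
$\Sigma_0(d)$ lying over $Y$ has dimension $\dim A$.

Let $(y,L)\in\Sigma'$. As the summands of $M(L)$ are pairwise non--isomorphic,
the nilpotent endomorphism induced by $y$ lies in $\rad\End M(L)$. The
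summands have length at most $6|e|$ over the Auslander algebra. By the
Harada--Sai lemma (\cite{ARS}, VI.1), a composite of $2^l-1$ non--isomorphisms
between indecomposable modules of length at most $l$ is zero. Hence $y^h=0$ on
$M(L)$, and so also on its subquotient $W$.

In (\ref{fibre}) we have $|w-2j|=c\,|e_i-e_{i+1}|>h$. Let $d'$ be obtained from
$d$ by moving one unit from the larger of $d_i,d_{i+1}$ to the smaller. By
Lemma \ref{grass}(a) and (c), over each point of the image of $\Sigma'$ in $S$
the fibre of $\Sigma_0(d')$ has larger dimension than that of $\Sigma'$. Thus
$v(d')>0$, contrary to Corollary \ref{first}(b), q.e.d.

\section{Reduction to six blocks}

In this section $m$ is fixed. In view of Proposition \ref{symm}, we write
types as partitions, that is, in decreasing order. As usual, $d\dom D$ means
that $|d|=|D|$ and $d_1+\dots+d_i\le D_1+\dots+D_i$ for all $i$. In this case
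$\frac12(\|D\|^2-\|d\|^2)$ is an integer, and it is positive unless $d=D$.
Denote by $d^{[2]}$ the partition in which each part of $d$ is taken twice.
Then $d\dom D$ implies $d^{[2]}\dom D^{[2]}$.

For a partition $D=(D_1,\dots,D_6)$, zero parts being allowed, put
$\kappa(D)=0$ if $D_1=D_3$ and $D_4=D_6$, and $\kappa(D)=1$ otherwise. Let
\[
\psi(D)=\tfrac12\|D\|^2-\kappa(D).
\]

\begin{theorem}\label{reduce}
If $d\dom D=(D_1,\dots,D_6)$, then $g(d)\le\psi(D)$.
\end{theorem}

\Proof For $d=D$ this follows from Corollary \ref{first}(b) and Proposition
\ref{six}. It also holds if $d\ne D$ and $v(d)\le0$, since then
$g(d)\le\frac12\|D\|^2-1$.

Use induction on $n=|d|$. Let $\eta$ be the maximum of $g(d)-\psi(D)$ over all
pairs $d\dom D$ of size $n$, and suppose that $\eta>0$. Then $\eta$ is an
integer. Among the pairs attaining it, choose one with $\|d\|$ maximal and,
subject to this, $\|D\|$ minimal. By the first paragraph $v(d)>0$, and
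therefore $t=\ell(d)\ge7$.

Let $j\ge0$ be the largest index smaller than $t$ with
$d_1+\dots+d_j=D_1+\dots+D_j$. Then $j\le5$. If $j\ge1$, the partial sums with
$j-1$ and $j+1$ terms show that
\begin{equation}\label{gap}
d_j\ge D_j\ge D_{j+1}>d_{j+1}.
\end{equation}
Thus $\widetilde D=(d_1,\dots,d_j,D_{j+1},\dots,D_6)$ is a partition and
$d\dom\widetilde D\dom D$. If $\widetilde D\ne D$, then
$\psi(\widetilde D)\le\frac12\|D\|^2-1\le\psi(D)$, contrary to the choice of
the pair. Hence $d_i=D_i$ for $i\le j$.

Suppose first that $j\le2$. Take the index $i\ge3$ given by Proposition
\ref{raise}. The decreasing rearrangement of $d+\eps_i-\eps_{i+1}$ is
$d^+=d+\eps_p-\eps_q$, where $p$ is the first index with $d_p=d_i$ and $q$ is
the last one with $d_q=d_{i+1}$. By (\ref{gap}), $j<p<q\le t$. Only the partial
sums with $p,\dots,q-1$ terms change. They grow by one, and they were strictly
smaller than those of $D$. So $d^+\dom D$. As $g(d^+)\ge g(d)$ and
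$\|d^+\|>\|d\|$, this is a contradiction.

Suppose now that $j\ge3$. Then $D=(D',D'')$ and $d=(D',d'')$, where $D'$ and
$D''$ have three terms and $d''\dom D''$. Theorem \ref{double} and the first
paragraph give
\[
2g(d)\le\psi\bigl((D')^{[2]}\bigr)+g\bigl((d'')^{[2]}\bigr).
\]
Since $\kappa(D)$ is the maximum of $\kappa((D')^{[2]})$ and
$\kappa((D'')^{[2]})$, we also have
\[
\psi\bigl((D')^{[2]}\bigr)+\psi\bigl((D'')^{[2]}\bigr)
\le\|D\|^2-\kappa(D)=2\psi(D)+\kappa(D).
\]
Consequently
\[
2\eta\le\kappa(D)+g\bigl((d'')^{[2]}\bigr)-\psi\bigl((D'')^{[2]}\bigr).
\]
If all parts of $D$ are equal, then $\kappa(D)=0$ and $(d'')^{[2]}$ has size
$n$, so $2\eta\le\eta$. Otherwise $(d'')^{[2]}$ has size $2|D''|<n$, and the
induction hypothesis gives $2\eta\le1$. Both are impossible, q.e.d.

\medskip
In one case with $\kappa(D)=0$ we need to gain a further unit.

\begin{lemma}\label{extra}
Let $D=((b+1)^3,b^3)$, and let $d$ be a partition of $6b+3$ with $d_1\le b+1$
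and $d_3\le b$. Then $g(d)\le\frac12\|D\|^2-1$.
\end{lemma}

\Proof Take a counterexample with $\|d\|$ maximal. As $d\dom D$ and $d\ne D$,
we have $v(d)>0$, so $\ell(d)\ge7$. Proposition \ref{raise} yields a partition
$d^+$ with $g(d^+)\ge g(d)$ and $\|d^+\|>\|d\|$. Its parts are at most $b+1$,
and by the choice of $d$ three of them must equal $b+1$. This means that
$d=(D',d'')$ with $D'=(b+1,b+1,b)$. Then $d''\dom D''=(b+1,b,b)$, and Theorems
\ref{double} and \ref{reduce} give
\[
2g(d)\le\psi\bigl((D')^{[2]}\bigr)+\psi\bigl((D'')^{[2]}\bigr)=\|D\|^2-2 ,
\]
a contradiction, q.e.d.

\begin{definition}\label{Phi}
Let $d$ be a partition with $\ell(d)\ge6$. Let $j\in\{0,\dots,5\}$ be the
least index such that $(6-j)d_{j+1}\le\sum_{i>j}d_i$. Put $h=6-j$ and
\[
\tau=\frac1h\sum_{i>j}d_i,\qquad
\Phi(d)=\frac12\Bigl(h\tau^2-\sum_{i>j}d_i^2\Bigr).
\]
Call $\tau$ the {\bf level} of $d$. For an arbitrary type with $\ell(d)\ge6$,
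define $\tau$ and $\Phi(d)$ by rearranging its terms.
\end{definition}

The index $j$ exists, since $j=5$ satisfies the inequality. We have
$1\le d_{j+1}\le\tau$. If $j\ge1$, the minimality of $j$ gives $d_j>\tau$.
Write $h\tau=hb+r$ with integers $b\ge1$ and $0\le r<h$, and put
\[
D=(d_1,\dots,d_j,(b+1)^r,b^{h-r}).
\]
This is a partition with six parts. Since $d_i\le D_i$ for $i\le6$, we have
$d\dom D$. The integer $\frac12(\|D\|^2-\|d\|^2)$ exceeds $\Phi(d)$ by
$r(h-r)/(2h)$, which lies strictly between $0$ and $1$ if $r>0$. Put $\theta=0$
if $r=0$ and $\theta=1$ if $r>0$. Then
\begin{equation}\label{floor}
\lfloor\Phi(d)\rfloor=\tfrac12(\|D\|^2-\|d\|^2)-\theta
=\tfrac12\Bigl(hb^2+2br+r-\sum_{i>j}d_i^2\Bigr)-\theta .
\end{equation}

\begin{corollary}\label{upper}
If $\ell(d)\ge6$, then $p(d)\le1+\lfloor\Phi(d)\rfloor$.
\end{corollary}

\Proof By Corollary \ref{first}(a) and (\ref{floor}), it suffices to show that
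$g(d)\le\frac12\|D\|^2-\theta$ for every $m$. This follows from Theorem
\ref{reduce} unless $r>0$ and $\kappa(D)=0$. In that case both $b+1$ and $b$
occur in $D$, so $D=((b+1)^3,b^3)$ and $j+r=3$. Then $j\le2$, whence $d_3\le b$,
and Lemma \ref{extra} applies, q.e.d.

\section{Parabolic subgroups}

We begin with the lower bound. It combines a dimension count in the manner of
\cite{Ro} with the tangent space argument of Richardson \cite{Ri}, in the
graded form used by Vinberg \cite{Vi}. For $a=(a_1,a_2,a_3,a_4)$ put
\[
F(a)=a_1a_2+a_2a_3+a_3a_4-\tfrac12\|a\|^2 .
\]

\begin{lemma}\label{graded}
If $e$ and $a=(a_1,\dots,a_4)$ are types with $|e|=|a|>0$, then
\[
\md(e)\ge1+F(a)-\tfrac12\|e\|^2 .
\]
\end{lemma}

\Proof Divide an ordered basis $u_1,\dots,u_{|e|}$ into consecutive blocks of
sizes $e_1,e_2,\dots$, and let $V_i$ be spanned by all blocks but the first
$i$. Give the first $a_1$ basis vectors degree $1$, the next $a_2$ degree $2$,
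and so on. This grades $\fn=\fn(e)$ and the Lie algebra $\fp$ of $P=P(e)$. Let
$l_i$ be the number of pairs $(u_p,u_q)$ lying in one block with
$\deg u_q-\deg u_p=i$. Then
\[
\dim\fn_1=a_1a_2+a_2a_3+a_3a_4-l_1,\qquad
\dim\fp_0=\tfrac12(\|a\|^2+l_0),\qquad l_0+2l_1\le\|e\|^2 .
\]
The group $P_0=\fp_0^\times$ acts on $\fn_1$, and the scalars act trivially. So
for this action
\[
\pa\fn_1\ge\dim\fn_1-\dim\fp_0+1\ge1+F(a)-\tfrac12\|e\|^2 .
\]

Let $\xi\in\fn_1$. Its stabilizers in $P$ and $P_0$ are the unit groups of its
centralizers in $\fp$ and $\fp_0$. Hence the tangent spaces of its two orbits
are $[\fp,\xi]$ and $[\fp_0,\xi]$. As $[\fp,\xi]\cap\fn_1=[\fp_0,\xi]$, the
orbit $P_0\cdot\xi$ is open in $(P\cdot\xi)\cap\fn_1$. Thus every $P$--orbit
meets $\fn_1$ in finitely many $P_0$--orbits, and Lemma \ref{corr} gives
$\pa\fn_1\le\md(e)$, q.e.d.

\begin{proposition}\label{lower}
If $\ell(d)\ge6$, then $\md(d)\ge1+\lfloor\Phi(d)\rfloor$.
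\end{proposition}

\Proof Take $j,h,b,r,\theta$ as in (\ref{floor}) for the rearranged type, and
put $e_i=\min(d_i,b)$. This replaces the $j$ largest terms by $b$ and keeps the
others, so $|e|=6b+r$. Let $a=b\,(1,2,2,1)+z$, where for $r=0,\dots,5$ the
vector $z$ is respectively
\[
(0,0,0,0),\ (1,0,0,0),\ (1,1,0,0),\ (1,1,1,0),\ (1,1,1,1),\ (1,2,1,1).
\]
Then $|a|=|e|$ and $F(a)=3b^2+br+F(z)=3b^2+br+r/2-\theta$. By (\ref{floor}),
$F(a)-\frac12\|e\|^2=\lfloor\Phi(d)\rfloor$. Since $\md(d)\ge\md(e)$, Lemma
\ref{graded} completes the proof, q.e.d.

\medskip
It remains to see that decomposable modules do not give more parameters. For a
real vector $z$ with non--negative coordinates put
$Q(z)=\frac1{12}|z|^2-\frac12\|z\|^2$.

\begin{lemma}\label{super}
Let $d,d'$ be types with $\ell(d)\ge6$ and $\ell(d')\ge6$.
\begin{itemize}
\item[(a)] $\Phi(d)=\max\{Q(z)\mid 0\le z\le d\}$. In particular, $\Phi$ is
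monotone.
\item[(b)] If $\ell(d+d')\ge7$, then $\Phi(d+d')\ge\Phi(d)+\Phi(d')+1$.
\end{itemize}
\end{lemma}

\Proof (a) Let $\tau$ be the level of $d$ and put $u_i=\min(d_i,\tau)$. Then
$|u|=6\tau$ and $Q(u)=\Phi(d)$. For $\sigma\ge0$ let
\[
\varphi(\sigma)=\sum_i\,\max_{0\le z_i\le d_i}
\bigl(\sigma z_i-\tfrac12z_i^2\bigr)-3\sigma^2 .
\]
Then $Q(z)\le\varphi(|z|/6)$ for $0\le z\le d$, and $\varphi(\tau)=Q(u)$. The
derivative $\varphi'(\sigma)=\sum\min(d_i,\sigma)-6\sigma$ is concave and
vanishes at $0$ and at $\tau>0$. So it is non--negative before $\tau$ and
non--positive after it, and $\varphi$ attains its maximum at $\tau$.

(b) Let $u'$ be the analogous vector for $d'$. All non--zero coordinates of
$u$ and $u'$ are at least $1$. As $\ell(d+d')\ge7$, the support of $d'$ has a
subset $I$ of six elements which does not contain the support of $d$. Then
\[
Q(u+u')-Q(u)-Q(u')=\sum_iu'_i(\tau-u_i)\ge\sum_{i\in I}(\tau-u_i)
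=\sum_{i\notin I}u_i\ge1 ,
\]
and (a) applies, q.e.d.

\medskip
We now come to the main theorem.

\begin{theorem}\label{main}
Let $k$ be algebraically closed and let $P\subset GL_n(k)$ be a parabolic
subgroup whose diagonal blocks, taken in any order, have sizes
$d_1\ge\dots\ge d_t\ge1$. Then
\[
\md P=
\begin{cases}
0&\mbox{if } t\le5,\\
d_6&\mbox{if } t=6,\\
1+\lfloor\Phi(d)\rfloor&\mbox{if } t\ge7.
\end{cases}
\]
\end{theorem}

\Proof In this proof $d$ denotes the sequence of block sizes in their actual
order. For $t\ge7$ the lower bound is Proposition \ref{lower}. The same
proposition gives $\md(1^6)\ge1$, so Proposition \ref{KS} yields the lower
bound for $t=6$.

By Proposition \ref{KS}, $\md(d)=\sum_{\nu=1}^cp(e^\nu)$ for some types with
$p(e^\nu)\ge1$ and $e=\sum e^\nu\le d$. By Proposition \ref{six},
$\ell(e^\nu)\ge6$ for all $\nu$. If $t\le5$, then $c=0$ and we are done.
Suppose that $t\ge6$, so that $c\ge1$.

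Let $\ell(e)=6$. Then all $e^\nu$ have the same support $I$, and $\md(d)=c$ by
Theorem \ref{tame}. Moreover $d_i\ge c$ for $i\in I$, which settles the case
$t=6$. If $t\ge7$, take an index $l\notin I$. Lemma \ref{super}(a) gives
\[
\Phi(d)\ge Q\Bigl(\eps_l+c\sum_{i\in I}\eps_i\Bigr)=c-\tfrac5{12},
\]
whence $c\le1+\lfloor\Phi(d)\rfloor$.

Let $\ell(e)\ge7$. If $c\ge2$, we can number the summands so that
$\ell(e^1+e^2)\ge7$. Corollary \ref{upper} and $c-1$ applications of Lemma
\ref{super}(b) give
\[
\md(d)\le c+\sum_\nu\Phi(e^\nu)\le1+\Phi(e)\le1+\Phi(d),
\]
q.e.d.

\medskip
Thus $\md P$ depends neither on the characteristic nor on the order of the
blocks. We list some further consequences.

\begin{corollary}
Let $P$ be as in Theorem \ref{main} and let $B\subset P$ be a Borel subgroup.
\begin{itemize}
\item[(a)] If $t\ge7$ and $d_1\le n/6$, then
\[
\md P=1+\left\lfloor\frac{n(n-6)}{12}\right\rfloor-\dim P/B
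=\md B-\dim P/B .
\]
\item[(b)] If $t\ge7$, then $\md(cd)=1+\lfloor c^2\Phi(d)\rfloor$ for every
integer $c\ge1$.
\item[(c)] $\md P=1$ if and only if either $t=6$ and $d_6=1$, or $t=7$ and
$d_5=1$.
\end{itemize}
\end{corollary}

\Proof In (a) we have $j=0$ for both $P$ and $B$, and
$\dim P/B=\frac12(\|d\|^2-n)$. Claim (b) holds because $\Phi$ is homogeneous of
degree two. For (c) use the monotonicity of $\Phi$ and the values
$\Phi(1^8)=4/3$, $\Phi(2^5,1^2)=1$ and $\Phi(a^4,1^3)=3/4$ for $a\ge2$, q.e.d.

\subsection*{Remark}

Let $U$ be the unipotent radical of $B$. By \cite{GMR}, \S5, the modality of
$U$ on its Lie algebra is $\md B+n-1$. Theorem \ref{main} shows that it equals
$\lfloor n(n+6)/12\rfloor$. This is the exponent in Lim's conjecture on the
number of conjugacy classes of the unitriangular group (cf.\ \cite{Lim},
Conjecture 1.1), which agrees with the available data for $n\le16$.

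The proof of Theorem \ref{double} uses that the two halves of a chain can be
chosen independently. For flags in a symplectic or orthogonal space they are
dual to each other, so these groups would require a different argument.

\begin{thebibliography}{GMR}

\bibitem[ARS]{ARS} M. Auslander, I. Reiten, S. Smal\o: Representation Theory
of Artin Algebras. Cambridge University Press, 1995.

\bibitem[BH]{BH} T. Br\"ustle, L. Hille: Finite, tame, and wild actions of
parabolic subgroups in $GL(V)$ on certain unipotent subgroups. J. Algebra
{\bf 226} (2000), 347--360.

\bibitem[DR]{DR} V. Dlab, C.M. Ringel: The module theoretical approach to
quasi--hereditary algebras. In: Representations of Algebras and Related
Topics, London Math. Soc. Lecture Note Ser. {\bf 168} (1992), 200--224.

\bibitem[DG]{DG} Y.A. Drozd, G.-M. Greuel: Semicontinuity for representations
of one--dimensional Cohen--Macaulay rings. Math. Ann. {\bf 306} (1996),
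371--389.

\bibitem[GG]{GG} R. Goddard, S.M. Goodwin: On commuting varieties of parabolic
subalgebras. arXiv:1606.02262.

\bibitem[GMR]{GMR} S.M. Goodwin, P. Mosch, G. R\"ohrle: On the coadjoint
orbits of maximal unipotent subgroups of reductive groups. arXiv:1409.4591.

\bibitem[HR]{HR} L. Hille, G. R\"ohrle: A classification of parabolic
subgroups of classical groups with a finite number of orbits on the unipotent
radical. Transform. Groups {\bf 4} (1999), 35--52.

\bibitem[JR]{JR} U. J\"urgens, G. R\"ohrle: MOP---algorithmic modality
analysis for parabolic group actions. Experiment. Math. {\bf 11} (2002),
57--67.

\bibitem[Kac]{Kac} V.G. Kac: Infinite root systems, representations of graphs
and invariant theory. Invent. Math. {\bf 56} (1980), 57--92.

\bibitem[Kn]{Kn} H. Kn\"orrer: Torsionsfreie Moduln bei Deformation von
Kurvensingularit\"aten. In: Lecture Notes in Math. {\bf 1273}, Springer, 1987.

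\bibitem[Lim]{Lim} M.Y. Lim: Maximizing the sum of arcs and chains in
3--noncrossing set partitions. arXiv:2612.04923.

\bibitem[PR]{PR} V.L. Popov, G. R\"ohrle: On the number of orbits of a
parabolic subgroup on its unipotent radical. In: Algebraic Groups and Lie
Groups, Austral. Math. Soc. Lect. Ser. {\bf 9} (1997), 297--320.

\bibitem[Ri]{Ri} R.W. Richardson: Conjugacy classes in Lie algebras and
algebraic groups. Ann. of Math. {\bf 86} (1967), 1--15.

\bibitem[R\"o]{Ro} G. R\"ohrle: A note on the modality of parabolic subgroups.
Indag. Math. (N.S.) {\bf 8} (1997), 549--559.

\bibitem[Vi]{Vi} E.B. Vinberg: The Weyl group of a graded Lie algebra. Math.
USSR Izv. {\bf 10} (1976), 463--495.

\end{thebibliography}

\end{document}
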